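\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\SL{\mathrm{SL}(2,\R)}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{defin}[proposition]{Definition}

\begin{document}

\title[Analytic cocycles over circle maps]{A Ma\~n\'e--Bochi theorem for analytic cocycles over analytic circle maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Bourgain--Jitomirskaya continuity theorem does not extend from rotations to analytic circle diffeomorphisms. For a dense $G_\delta$ set of rotation numbers in the Arnold family, every analytic $\SL$ cocycle which is not uniformly hyperbolic is a limit, in the analytic topology, of cocycles with zero Lyapunov exponent. Over an analytic critical circle map, the same is true if and only if the rotation number fails the Brjuno condition. For Schr\"odinger operators over these maps, the exponent vanishes on a dense subset of the spectrum at every coupling. We also obtain analytic potentials over minimal analytic diffeomorphisms whose exponent is a discontinuous function of the energy.
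\end{abstract}
\maketitle

\section{Introduction}

Let $f$ be an orientation-preserving homeomorphism of $\T=\R/\Z$ with irrational rotation number $\alpha$, and let $\mu$ be its invariant probability measure. A continuous map $A:\T\to\SL$, called a cocycle, has the Lyapunov exponent
\begin{equation}\label{eq:LE}
L(A)=\inf_{m\ge1}\frac1m\int\log\|A^{(m)}\|\,d\mu,\qquad
A^{(m)}(x)=A(f^{m-1}x)\cdots A(x).
\end{equation}
Our subject is the continuity of $L$ when both $f$ and $A$ are real-analytic.

The exponent is always continuous at uniformly hyperbolic cocycles, and at cocycles with $L=0$. The Ma\~n\'e--Bochi theorem \cite{Bo} says that in the $C^0$ topology there are no other points of continuity. At the opposite extreme, if $f$ is a rotation, then $L$ is continuous everywhere in the analytic topology, for every irrational $\alpha$. This was proved by Bourgain and Jitomirskaya \cite{BJ} (see \cite{JKS} for general cocycles), and it underlies Avila's global theory \cite{Av}.

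The spectral theory over nonlinear circle maps was initiated by Jitomirskaya and Koci\'c \cite{JKo}. If $\alpha$ satisfies Yoccoz's condition $\mathcal H$, an analytic diffeomorphism is analytically conjugate to a rotation \cite{Y2}, and the analytic theory carries over. Since \cite{BJ} needs no arithmetic assumption, one may ask whether continuity survives without $\mathcal H$. We are not aware of an earlier result in either direction. We show that it does not survive, and that the full $C^0$ dichotomy can take its place.

\subsection{Discontinuity in the analytic category}

We consider two classes of maps. The first is the Arnold family of diffeomorphisms
\[
f_a(x)=x+a+\frac{b}{2\pi}\sin2\pi x,\qquad 0<b<1\ \text{fixed}.
\]
Every irrational $\alpha$ is the rotation number of $f_a$ for exactly one $a=a(\alpha)$. The second consists of the \emph{critical circle maps}: analytic orientation-preserving homeomorphisms with a single critical point, which is cubic. The case $b=1$ is an example. All these maps are minimal when $\alpha$ is irrational \cite{Y1}.

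Let $p_n/q_n$ be the convergents of $\alpha$. Recall that $\alpha$ is a Brjuno number if
\[
\sum_n\frac{\log q_{n+1}}{q_n}<\infty .
\]
Denote by $R_t$ the rotation of $\R^2$ by the angle $\pi t$. We write $C^\omega_h$ for the space of real functions, or cocycles, which extend holomorphically to $|\operatorname{Im}x|<h$ and continuously to its closure.

\begin{theorem}\label{thm:MB}
For every $0<b<1$ there is a dense $G_\delta$ set $\mathcal G_b$ of irrationals with the following property. Assume that either
\begin{enumerate}
\item $f=f_{a(\alpha)}$ with $\alpha\in\mathcal G_b$, or
\item $f$ is a critical circle map whose rotation number is irrational and not Brjuno.
\end{enumerate}
If $A$ is H\"older continuous and not uniformly hyperbolic, then $L(R_{t_j}A)=0$ for some sequence $t_j\to0$.

Consequently, in each space $C^\omega_h$ the points of continuity of $L$ are exactly the cocycles which are uniformly hyperbolic or have zero exponent, and these form a dense $G_\delta$ set.
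\end{theorem}

Over rotations, points of discontinuity were constructed by Wang and You \cite{WY} in the $C^\infty$ topology, and by Ge, Wang, You and Zhao \cite{GWYZ} in the Gevrey classes $G^s$, $s>2$. Bocker and Viana \cite{BV} gave H\"older examples over Bernoulli shifts. Bochi and Fayad \cite{BF} lowered the exponent of a fixed cocycle by weak or $C^0$ perturbations of the base. In Theorem~\ref{thm:MB} the base is fixed and analytic, the cocycle is arbitrary, and the perturbation is a constant rotation.

\subsection{Sharpness of the Brjuno condition}

Following Avila and Krikorian \cite{AK}, call a $C^1$ cocycle \emph{monotonic} if the argument of $A(x)\xi$ has positive $x$-derivative for all $x$ and all $\xi\ne0$. Such cocycles form a $C^1$-open set. They are not homotopic to a constant, and hence are never uniformly hyperbolic. The basic example is due to Herman \cite{H2}:
\[
Y_\lambda(x)=R_{2x}\begin{pmatrix}\lambda&0\\0&\lambda^{-1}\end{pmatrix},\qquad\lambda>1.
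\]

\begin{theorem}\label{thm:Brjuno}
Let $f$ be a critical circle map or a $C^2$ diffeomorphism, with Brjuno rotation number. Then $L$ is continuous in the $C^1$ topology on the set of monotonic cocycles, and $L(Y_\lambda)\ge\log\lambda-C(f)$. In particular, the conclusion of Theorem~\ref{thm:MB} fails for $f$.
\end{theorem}

Thus the threshold is already visible in one explicit family.

\begin{corollary}\label{cor:Herman}
Let $f$ be a critical circle map with irrational rotation number $\alpha$, and let $\lambda>1$. The function $t\mapsto L(R_tY_\lambda)$ is continuous if $\alpha$ is Brjuno. Otherwise it is discontinuous on a set of positive Lebesgue measure.
\end{corollary}

\subsection{Schr\"odinger operators}

For $v:\T\to\R$ consider the operators
\[
(H_x\psi)(n)=\psi(n+1)+\psi(n-1)+v(f^nx)\psi(n)
\]
on $\ell^2(\Z)$, and let $L(E)$ be the exponent of their transfer matrices at energy $E$. Over an irrational rotation, $L(E)\ge\log\lambda$ for $v(x)=2\lambda\cos2\pi x$ \cite{H2}, and $L$ is uniformly positive for every large multiple of a non-constant analytic function \cite{SS}.

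\begin{theorem}\label{thm:Schr}\leavevmode
\begin{enumerate}
\item Let $f$ be as in Theorem~\ref{thm:MB} and let $v$ be H\"older continuous. Then $L(E)=0$ almost everywhere with respect to the density of states, and on a dense $G_\delta$ subset of the spectrum.
\item Fix $0<b<1$ and $h>0$. For every $v$ in a residual subset of $C^\omega_h$ there is a dense set of irrationals $\alpha$ for which $E\mapsto L(E)$ is discontinuous over $f_{a(\alpha)}$.
\end{enumerate}
\end{theorem}

So the lower bounds of \cite{H2,SS} fail at every coupling. Discontinuity in the energy was found by Johnson \cite{J1} for almost periodic potentials, and recently by Xu and Zhang \cite{XZ} for Gevrey potentials over rotations. By \cite{BJ}, the analytic class cannot be reached over a rotation.

\subsection{Structure of the paper, and a clustering criterion}

The measure $\mu$ can concentrate near the almost periodic orbits which are left when a parabolic cycle disappears. The following definition measures this effect.

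\begin{defin}\label{def:cl}
A minimal circle homeomorphism $f$ is \emph{clustering} if there are $\kappa>0$, an infinite set $\mathcal I$ of indices along which $q_{n+1}/q_n\to\infty$, numbers $\delta_n\to0$ and arcs $U_n$, $n\in\mathcal I$, such that
\[
\mu(U_n)\ge\frac{\kappa}{q_n},\qquad
\max_{0\le j<q_n}|f^jU_n|\le\delta_n,\qquad
\sum_{n\in\mathcal I}\frac{\log(1/\delta_n)}{q_n}=\infty .
\]
\end{defin}

Our main estimate, Proposition~\ref{prop:main}, states that over a clustering map the exponent vanishes almost everywhere with respect to the density of states. The mechanism is potential-theoretic. Orbits spend a definite fraction of time close to one sequence of period $q_n$. If the exponent were positive, the bands of this sequence would be very short. A definite part of the density of states would then lie on $q_n$ short intervals. Summing over $n$ makes its logarithmic energy infinite, which the Thouless formula forbids. The statement is reminiscent of the theorem of Damanik and Lenz \cite{DL} on subshifts satisfying Boshernitzan's condition, although here the exponent need not vanish on the whole spectrum.

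Section~\ref{s:aux} collects the facts we need about the density of states. The main estimate is proved in Section~\ref{s:main}, and the three theorems in Sections~\ref{s:1}--\ref{s:3}.

\subsection{Remaining questions}

For diffeomorphisms, our results do not decide whether every non-Brjuno rotation number can occur in Theorem~\ref{thm:MB}. For Brjuno rotation numbers, they give continuity only at monotonic cocycles.

\section{Two auxiliary propositions}\label{s:aux}

In this section $f$ may be any homeomorphism of a compact metric space, with an ergodic measure $\mu$. We treat simultaneously the families
\[
\text{(R)}\quad A_t=R_tA,\ \ t\in\T,
\qquad\qquad
\text{(S)}\quad A_t=\begin{pmatrix}t-v&-1\\1&0\end{pmatrix},\ \ t\in\R,
\]
with $A$ or $v$ continuous. In case (R) the matrix $A_t$ is defined up to sign, which is immaterial. Write $L(t)=L(A_t)$, and let $\Sigma$ be the set of $t$ for which $A_t$ is not uniformly hyperbolic. We denote by $I^\sigma$ the closed $\sigma$-neighbourhood of an interval $I$, and put $D(t,r)=[t-r,t+r]$.

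\subsection{Winding}

Identify the projective line with $\R/\Z$, oriented so that the image of any line under $A_t(x)$ is non-decreasing in $t$. Let $M=M_t$ be a finite product of matrices $A_t(x_j)$. Lift its projective action to homeomorphisms $F_t$ of $\R$ depending continuously on $t$. For $I=[s,t]$ set
\[
w(M,I)=\min_y\,(F_t(y)-F_s(y))\ \ge0 .
\]
The oscillation of $F_t(y)-y$ in $y$ is less than $1$, so that of $F_t-F_s$ is less than $2$. It follows that
\begin{equation}\label{eq:add}
-1\le w(M'M,I)-w(M',I)-w(M,I)\le5 .
\end{equation}
Therefore there is a number $N(I)$ such that
\begin{equation}\label{eq:N}
\Big|N(I)-\frac1m\int w(A^{(m)}(x),I)\,d\mu(x)\Big|\le\frac5m
\qquad(m\ge1).
\end{equation}
In particular, $N(I)$ depends continuously on the family, on $f$ and on $\mu$. If $f$ is uniquely ergodic, \eqref{eq:add} also gives $w(A^{(m)}(x),I)/m\to N(I)$ uniformly in $x$.

Suppose that $A$ or $v$ is $\nu$-H\"older. Let $M$, $M'$ be the products along two sequences $(x_j)$, $(x'_j)$ with $\operatorname{dist}(x_j,x_j')\le\delta$ for all $j$. Then
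\begin{equation}\label{eq:comp}
w(M,I^\sigma)\ge w(M',I),\qquad\sigma=C\delta^\nu .
\end{equation}
Indeed, suitable lifts of the one-step maps satisfy $F_{x_j,t-\sigma}\le F_{x_j',t}\le F_{x_j,t+\sigma}$, and these inequalities are preserved by composition.

\subsection{The Thouless formula}

\begin{proposition}\label{prop:Th}
The function $N$ extends to a non-atomic probability measure, the density of states, and
\begin{equation}\label{eq:Th}
L(t)=c_A+\int k(t-s)\,dN(s).
\end{equation}
In case \textup{(S)}, $c_A=0$ and $k(t)=\log|t|$. In case \textup{(R)},
\[
c_A=\int\log\frac{\|A\|+\|A\|^{-1}}2\,d\mu,\qquad k(t)=\log|e^{2\pi it}-1| .
\]
If $f$ is minimal, then $\operatorname{supp}N=\Sigma$.
\end{proposition}

\begin{proof}
In case (S) these are the oscillation theorem, the Thouless formula and Johnson's theorem; see \cite{DF,J2}.

In case (R) identify $\R^2$ with $\C$ and write $A\zeta=u\zeta+u'\bar\zeta$, so that $2|u|=\|A\|+\|A\|^{-1}$. In the coordinates $(\zeta,\bar\zeta)$, and with $z=e^{2\pi it}$,
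\[
e^{\pi it}A_t=\begin{pmatrix}z&0\\0&1\end{pmatrix}
\begin{pmatrix}u&u'\\\bar u'&\bar u\end{pmatrix}.
\]
Pass to a minimal subset of the extension $(x,y)\mapsto(fx,y+\arg u(x))$, $y\in\R/2\pi\Z$, if $f$ is minimal, and in any case to an ergodic lift of $\mu$. (We only use uniquely ergodic $f$, so these choices are compatible.) Conjugation by $\operatorname{diag}(e^{iy},e^{-iy})$ replaces the second factor by
\[
|u|\begin{pmatrix}1&\eta\\\bar\eta&1\end{pmatrix},\qquad\eta=e^{-2iy}u'/u .
\]
This is a Szeg\H{o} cocycle with Verblunsky coefficients $-\bar\eta$. Up to a bounded error, $w(A^{(m)}(x),I)$ counts the $t\in I$ for which a fixed line is mapped to a fixed line, that is, the zeros of a paraorthogonal polynomial. So $N$ is the density of zeros. The assertions are now the Thouless formula \cite[Section 10.5]{Si} and Johnson's theorem \cite{GJ,DFLY} for Szeg\H{o} cocycles.
\end{proof}

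For a probability measure $\rho$ and small $\epsilon>0$ put
\[
P_\epsilon\rho(t)=\int\log^+\frac{\epsilon}{|t-s|}\,d\rho(s)
=\int_0^\epsilon\rho(D(t,r))\,\frac{dr}r .
\]
By \eqref{eq:Th},
\begin{equation}\label{eq:reg}
L(t)+P_\epsilon N(t)=c_A+\int k_\epsilon(t-s)\,dN(s),
\end{equation}
where the kernel $k_\epsilon(t)=k(t)+\log^+(\epsilon/|t|)$ is continuous. Since $L\ge0$, the number $P_\epsilon N(t)$ is finite for every $t$, and it decreases to $0$ with $\epsilon$.

\subsection{Periodic sequences}

\begin{proposition}\label{prop:per}
Let the base be a cycle of length $q$, and let $M$ be the product over one period. Then $\{L=0\}=\operatorname{supp}N$ is a union of $q$ closed intervals with disjoint interiors, called bands. Each band has $N$-measure $1/q$ and length at most $C/q$, where $C$ depends only on $\|v\|_\infty$ in case \textup{(S)} and is absolute in case \textup{(R)}. Moreover,
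\begin{equation}\label{eq:per}
|w(M^m,I)-mqN(I)|\le2\qquad(m\ge1).
\end{equation}
\end{proposition}

\begin{proof}
The bands are the closures of the components of $\{|\operatorname{Tr}M_t|<2\}$. The translation number of $F_t$ increases by $1$ across each band and is constant between bands. Its increment over $I$ is $qN(I)$, which gives \eqref{eq:per}.

By \eqref{eq:Th}, $N$ has constant potential on the union of the bands, so it is the equilibrium measure of this set. On this set it therefore dominates the equilibrium measure of any larger compact set. Take the larger set to be the circle in case (R), and $[-2-\|v\|_\infty,2+\|v\|_\infty]$ in case (S). Its equilibrium density is bounded below, and the bound on the lengths follows.
\end{proof}

\section{The main estimate}\label{s:main}

\begin{proposition}\label{prop:main}
Let $f$ be clustering, and consider a family \textup{(R)} or \textup{(S)} with $A$ or $v$ H\"older continuous. Then $L(t)=0$ for $N$-almost every $t$. In particular, $\{L=0\}$ is a dense $G_\delta$ subset of $\Sigma$.
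\end{proposition}

The second assertion follows from the first, because $\operatorname{supp}N=\Sigma$ and $L$ is non-negative and upper semicontinuous. Throughout the proof, $n\in\mathcal I$ is large.

\subsection{Comparison with a periodic sequence}

Shrinking $U_n$, assume that $\mu(U_n)=\kappa/q_n$ and $\kappa\le1/2$. Choose $x_n\in U_n$ and repeat the sequence $x_n,fx_n,\dots,f^{q_n-1}x_n$ periodically. Let $M_n$ be the product over one period, and let $L_n$, $N_n$ be the corresponding exponent and density of states. Unique ergodicity and \eqref{eq:per} show that $N_n\to N$ weakly, and that the constants in \eqref{eq:Th} converge to $c_A$. By \eqref{eq:reg}, for fixed $\epsilon$,
\begin{equation}\label{eq:conv}
L_n+P_\epsilon N_n\longrightarrow L+P_\epsilon N\quad\text{locally uniformly,}
\end{equation}
and the limit is continuous.

Put $\gamma=\kappa/2$ and $\sigma_n=C\delta_n^\nu$, as in \eqref{eq:comp}. Since $\sum1/q_n<\infty$, we still have
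\begin{equation}\label{eq:div}
\sum_{n\in\mathcal I}\frac{\log(1/\sigma_n)}{q_n}=\infty .
\end{equation}

\begin{lemma}\label{lem:dom}
If an interval $I$ contains $j\ge1$ bands of $N_n$, then $N(I^{\sigma_n})\ge\gamma j/q_n$.
\end{lemma}

\begin{proof}
Write $q=q_n$ and $d=|q_n\alpha-p_n|$, so that $1/(2q_{n+1})<d<1/q_{n+1}$. Let $m=\lfloor\kappa/(qd)\rfloor$. Then $mq\le q_{n+1}$.

The map $f^q$ moves every point by $\mu$-length $d$. Hence there is a half-open arc $J$ with $\mu(J)=d$ and $f^{iq}J\subset U_n$ for $0\le i<m$. For $x\in J$, the first $mq$ points of the orbit of $x$ stay within $\delta_n$ of the periodic sequence. By \eqref{eq:comp} and \eqref{eq:per},
\[
w(A^{(mq)}(x),I^{\sigma_n})\ge w(M_n^m,I)\ge mj-2 .
\]

Every orbit visits $J$ with frequency $d$, and consecutive visits are at least $q_{n+1}$ steps apart. So the blocks of length $mq$ which start at these visits are disjoint. Cut a long orbit at both ends of each block. Using the left inequality in \eqref{eq:add}, and $w\ge0$ for the remaining pieces, we obtain
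\[
N(I^{\sigma_n})\ge d(mj-4)\ge j\Big(\frac\kappa q-5d\Big).
\]
This proves the lemma, because $qd\le q_n/q_{n+1}\to0$.
\end{proof}

\subsection{Positive exponent forces short bands}

Assume, for a contradiction, that $N\{L>0\}>0$. By Egorov's theorem there are $\ell>0$ and a compact set $K$, contained in an interval of length $1/4$, such that $N(K)>0$, $L\ge\ell$ on $K$, and $P_\epsilon N\to0$ uniformly on $K$. Fix $\epsilon<1/20$ with
\begin{equation}\label{eq:eps}
\frac3\gamma P_{10\epsilon}N\le\frac\ell2\quad\text{on }K .
\end{equation}

\begin{lemma}\label{lem:short}
For large $n$, every band $B$ of $N_n$ such that $B^{\sigma_n}$ meets $K$ has length less than $\sigma_n$.
\end{lemma}

\begin{proof}
Let $t\in K\cap B^{\sigma_n}$, and suppose that $\beta=|B|\ge\sigma_n$. We estimate $P_\epsilon N_n(t')$ for $t'$ in the middle third of $B$.

If $r<\beta/3$, then $D(t',r)\subset B$. The average of $N_n(D(t',r))$ over the middle third is then at most $6r/(\beta q_n)$. So we may choose $t'$ with
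\[
\int_0^{\beta/3}N_n(D(t',r))\,\frac{dr}r\le\frac2{q_n}.
\]

If $\beta/3\le r\le\epsilon$, the interval $I=D(t',2r)$ contains $B$. Let $j\ge1$ be the number of bands it contains. At most $j+2\le3j$ bands meet $D(t',r)$. Since $\sigma_n\le3r$ and $|t-t'|\le2\beta/3+\sigma_n\le5r$, we have $I^{\sigma_n}\subset D(t,10r)$. Lemma~\ref{lem:dom} gives
\[
N_n(D(t',r))\le\frac{3j}{q_n}\le\frac3\gamma N(D(t,10r)).
\]

Integrating and using \eqref{eq:eps}, we find $P_\epsilon N_n(t')\le2/q_n+\ell/2$. On the other hand, $L_n(t')=0$ and $|t-t'|\le2\beta\le C/q_n$. Thus \eqref{eq:conv} yields
\[
P_\epsilon N_n(t')=L(t)+P_\epsilon N(t)+o(1)\ge\ell-o(1),
\]
uniformly in $B$ and $t$. The two bounds are incompatible for large $n$.
\end{proof}

\subsection{Summation over the scales}

Choose a small open neighbourhood $O$ of $K$ with $N(O\setminus K)\le\gamma N(K)/4$. Let $O'$ be an open neighbourhood of $K$ with compact closure in $O$. Since $N_n\to N$, at least $q_nN(K)/2$ bands meet $O'$. Let $Z_n$ be the union of their $\sigma_n$-neighbourhoods. For large $n$ it lies in $O$.

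Applying Lemma~\ref{lem:dom} to each component of $Z_n$, we get $N(Z_n)\ge\gamma N(K)/2$. Hence the set $S_n=Z_n\cap K$ satisfies
\begin{equation}\label{eq:Sn}
N(S_n)\ge\gamma N(K)/4 .
\end{equation}
By Lemma~\ref{lem:short}, each $t\in S_n$ lies in $B^{\sigma_n}$ for a band with $|B|<\sigma_n$. Then $B^{\sigma_n}\subset D(t,3\sigma_n)$, and Lemma~\ref{lem:dom} gives
\begin{equation}\label{eq:mass}
N(D(t,3\sigma_n))\ge\gamma/q_n\qquad(t\in S_n).
\end{equation}

Recall that $\sum_{i\ge n}1/q_i\le4/q_n$. Using \eqref{eq:mass} for the smallest index in the sum below, we obtain for all $t$ and $r$
\[
\sum_{n:\ t\in S_n,\ 3\sigma_n\le r}\frac1{q_n}\le\frac4\gamma N(D(t,r)).
\]
Integrate this against $dr/r$ over $(0,\epsilon)$, and against $dN(t)$ over $K$. The result is
\[
\sum_n\frac{N(S_n)}{q_n}\log\frac{\epsilon}{3\sigma_n}
\le\frac4\gamma\int_KP_\epsilon N\,dN .
\]
The right-hand side is finite by \eqref{eq:eps}. The left-hand side is infinite by \eqref{eq:div} and \eqref{eq:Sn}. This contradiction proves Proposition~\ref{prop:main}.\qed

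\section{Proof of Theorem~\ref{thm:MB}}\label{s:1}

It suffices to show that $f$ is clustering. Indeed, if $A$ is not uniformly hyperbolic, then $0\in\Sigma$ for the family (R), and Proposition~\ref{prop:main} provides the sequence $t_j$. The last assertion of the theorem follows because $R_{t_j}A\to A$ in $C^\omega_h$, uniform hyperbolicity is open, and $\{L=0\}$ is a $G_\delta$ set.

\subsection{The Arnold family}\label{ss:Arnold}

We use the approximation by parabolic parameters familiar from the construction of singular conjugacies \cite[Chapter XII]{H1}. For a reduced fraction $r=p/q$ with $q\ge2$, let $a_r$ be the largest $a$ for which $f_a$ has rotation number $r$.

The map $f_{a_r}$ has exactly one periodic orbit (see \cite{EKT}); we recall the reason. We have $f_{a_r}^q(x)\ge x+p$ for all $x$, and equality does not hold identically, since $f_{a_r}$ is entire and not injective on $\C$. So every periodic orbit is parabolic and attracts a one-sided real interval. By Fatou's theorem, the corresponding immediate basin in $\C/\Z$ contains a critical point. This basin is symmetric under complex conjugation, so it contains both critical points. Hence there is no second orbit.

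Thus $f_{a_r}$ is uniquely ergodic, and its invariant measure is uniform on the periodic orbit. Choose an open arc $U$ around a periodic point with $|f_{a_r}^jU|<e^{-q}$ for $0\le j<q$. As the irrational number $\alpha$ decreases to $r$, we have $a(\alpha)\to a_r$, and the invariant measures converge weakly. So there is $0<\eta_r\le q^{-4}$ such that, for irrational $\alpha\in(r,r+\eta_r)$ and $f=f_{a(\alpha)}$,
\[
\mu(U)\ge\frac1{2q},\qquad|f^jU|\le e^{-q}\quad(0\le j<q).
\]
For such $\alpha$ the fraction $r$ is a convergent $p_n/q_n$, and $q_{n+1}\ge q_n^3/2$.

Let $\mathcal G_b$ be the set of irrationals which belong to infinitely many of the intervals $(r,r+\eta_r)$. It is a dense $G_\delta$ set. For $\alpha\in\mathcal G_b$, Definition~\ref{def:cl} holds with $\kappa=1/2$ and $\delta_n=e^{-q_n}$.

\subsection{Critical circle maps}\label{ss:crit}

Let $0$ be the critical point. The map $\theta(x)=\mu[0,x]$ conjugates $f$ to the rotation by $\alpha$. Put $Q_n=\{f^{-j}0:0\le j<q_n\}$. Every gap of $Q_n$, that is, every component of its complement, has $\mu$-measure between $1/(2q_n)$ and $2/q_n$.

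We use Yoccoz's almost-parabolic bound, in the form given in \cite[Appendix]{PZ}; see also \cite[\S4.1]{dFdM}. The same bound was applied to the dimension of $\mu$ by Trujillo \cite{Tr}.

\begin{proposition}[Yoccoz]\label{prop:Y}
There is $C=C(f)$ with the following property. If a gap $G$ of $Q_n$ is divided by $Q_{n+1}$ into consecutive gaps $G_1,\dots,G_m$, then
\[
C^{-1}|G|\le\min(i,m+1-i)^2\,|G_i|\le C|G|\qquad(1\le i\le m).
\]
\end{proposition}

Let $\mathcal I$ be the set of large $n$ with $q_{n+1}\ge q_n^2$. The other indices contribute a finite amount to the Brjuno series, since $\sum(\log q_n)/q_n<\infty$. Hence
\[
\sum_{n\in\mathcal I}\frac{\log q_{n+1}}{q_n}=\infty .
\]

For $n\in\mathcal I$ set $U_n=\theta^{-1}[1/(3q_n),2/(3q_n)]$. If $0\le j,j'<q_n$, then $(j+j')\alpha$ lies within $2/q_{n+1}$ of $q_n^{-1}\Z$. So $\theta(f^jU_n)$ is at distance at least $1/(4q_n)$ from $\theta(Q_n)$. Therefore $f^jU_n$ lies in a single gap $G$ of $Q_n$, and it meets only those $G_i$ for which $\min(i,m+1-i)\ge q_{n+1}/(8q_n)$. Proposition~\ref{prop:Y} gives
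\[
|f^jU_n|\le C\frac{q_n}{q_{n+1}}\le Cq_{n+1}^{-1/2}\qquad(0\le j<q_n).
\]
Thus $f$ is clustering, with $\kappa=1/3$ and $\delta_n=Cq_{n+1}^{-1/2}$.\qed

\section{Proof of Theorem~\ref{thm:Brjuno}}\label{s:2}

We first bound the concentration of $\mu$. No arithmetic condition is needed here.

\begin{lemma}\label{lem:arcs}
Let $f$ be a critical circle map or a $C^2$ diffeomorphism, with irrational rotation number. There is $C_1$ such that, for large $n$, every arc of $\mu$-measure $4/q_n$ has length at least $q_n^{-C_1}$.
\end{lemma}

\begin{proof}
In the critical case let $l_n$ be the minimal length of a gap of $Q_n$. A gap is divided into at most $4q_{n+1}/q_n$ parts, so Proposition~\ref{prop:Y} gives
\begin{equation}\label{eq:rec}
l_{n+1}\ge c\,l_n(q_n/q_{n+1})^2 .
\end{equation}
Since $q_n$ grows at least exponentially, $l_n\ge q_n^{-C_1}$. An arc of measure $4/q_n$ contains a gap of $Q_n$, and the claim follows.

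For a diffeomorphism, let $d_n=|q_n\alpha-p_n|$ and $u_n(x)=|f^{q_n}x-x-p_n|$, and put $l_{n+1}=\min u_n$. This is the minimal length of an arc of measure $d_n$. Since $d_{n-1}<1/q_n$, it again suffices to prove \eqref{eq:rec}.

The first $q_n$ images of an arc of measure $d_{n-1}$ have disjoint interiors. Denjoy's distortion estimates therefore give $\sum_{j<q_n}(f^j)'\le C/l_n$ and $(f^{q_n})'\le C$. By the chain rule, $|u_n''|\le C/l_n$. Let $J$ be the arc of length $\sqrt{l_nl_{n+1}}\le l_n$ centred at a minimum point of $u_n$. Then $u_n\le Cl_{n+1}$ on $J$, and $\mu(J)\le d_{n-1}$. Cutting $J$ into arcs of measure at most $d_n$, we obtain
\[
\sqrt{l_nl_{n+1}}\le Cl_{n+1}\Big(\frac{d_{n-1}}{d_n}+1\Big)\le C'l_{n+1}\frac{q_{n+1}}{q_n},
\]
which is \eqref{eq:rec}.
\end{proof}

Next we trade a change of the parameter for a change of the phase. This use of monotonicity is familiar from \cite{AK}, and from the Lipschitz bounds on the density of states of monotone potentials in \cite{JKa,KZ}.

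Let $A$ be monotonic. Choose lifts $F_{x,t}=F_{x,0}+t$ of the action of $R_tA(x)$, continuous in $x\in\R$. There are $c_0>0$ and an integer $D_0$ such that
\[
\partial_xF_{x,t}\ge c_0,\qquad F_{x+1,t}=F_{x,t}+D_0,
\]
and the same $c_0,D_0$ can be used in a $C^1$ neighbourhood of $A$.

Lift $f$ and $\theta(x)=\mu[0,x]$ to $\R$, and denote by $F^{(m)}_{x,t}$ the composition of the lifts along $m$ steps of the orbit of $x$. Let $s=4/q_n$. The map $g=\theta^{-1}(\theta+s)$ commutes with $f$, and $g(x)\ge x+q_n^{-C_1}$ by Lemma~\ref{lem:arcs}. With $2r_n=c_0q_n^{-C_1}$ we get
\[
F^{(m)}_{x,t+2r_n}(0)\le F^{(m)}_{g(x),t}(0).
\]
The function $\Phi(y)=F^{(m)}_{\theta^{-1}(y),t}(0)$ satisfies $\Phi(y+1)=\Phi(y)+mD_0$. Hence
\[
\int w(A^{(m)}(x),[t,t+2r_n])\,d\mu(x)\le\int_0^1(\Phi(y+s)-\Phi(y))\,dy=mD_0s .
\]
By \eqref{eq:N}, $N(D(t,r_n))\le4D_0/q_n$ for all $t$. It follows that
\begin{equation}\label{eq:tail}
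\sup_tP_{r_n}N(t)\le\sum_{i\ge n}\frac{4D_0}{q_i}\log\frac{r_i}{r_{i+1}}
\le4D_0C_1\sum_{i\ge n}\frac{\log q_{i+1}}{q_i}.
\end{equation}

The right-hand side tends to $0$ by the Brjuno condition. By \eqref{eq:N} and \eqref{eq:reg}, $L(A)+P_{r_n}N(0)$ depends continuously on $A$. So $L$ is a locally uniform limit of continuous functions on the set of monotonic cocycles.

For $A=Y_\lambda$ we may take $c_0=D_0=2$, independently of $\lambda$, and $c_A\ge\log(\lambda/2)$. The lower bound follows from \eqref{eq:reg} and \eqref{eq:tail} with one fixed $n$. For large $\lambda$, therefore, $Y_\lambda$ is a point of continuity with positive exponent which is not uniformly hyperbolic.\qed

\begin{proof}[Proof of Corollary~\ref{cor:Herman}]
The Brjuno case is contained in Theorem~\ref{thm:Brjuno}. Otherwise, Theorem~\ref{thm:MB} shows that the zeros of $t\mapsto L(R_tY_\lambda)$ are dense, so this function is discontinuous wherever it is positive. Its integral is $\log\frac{\lambda+\lambda^{-1}}2>0$ by \eqref{eq:Th}; this is the Herman--Avila--Bochi formula \cite{AB}.
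\end{proof}

\section{Proof of Theorem~\ref{thm:Schr}}\label{s:3}

Part (1) follows from Proposition~\ref{prop:main} and Section~\ref{s:1}. For part (2) it is therefore enough to find, for a dense set of $\alpha\in\mathcal G_b$, an energy in the spectrum with positive exponent.

We indicate the dependence on the Arnold parameter by a subscript. By Johnson's theorem, $\Sigma_a$ is the union over $x$ of the spectra of $H_{a,x}$. We shall use three soft facts:
\begin{enumerate}
\item[(a)] The set $\{(a,E):E\in\Sigma_a\}$ is closed, since uniform hyperbolicity is open.
\item[(b)] An open interval which meets $\Sigma_a$ also meets $\Sigma_{a'}$ for $a'$ near $a$, since $H_{a',x}\to H_{a,x}$ strongly.
\item[(c)] On the set of $a$ for which $f_a$ is uniquely ergodic, $\mu_a$ and $N_a$ are weakly continuous. By \eqref{eq:LE}, $L_a(E)$ is upper semicontinuous there.
\end{enumerate}

\subsection{Parabolic parameters}

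Let $r=p/q$ and $a_r$ be as in Section~\ref{ss:Arnold}. Denote by $\mathcal B_r$ the union of the bands of the periodic orbit, so that $L_{a_r}>0$ outside $\mathcal B_r$. Every other orbit converges to the periodic one in both time directions. Hence, for non-periodic $x$, the essential spectrum of $H_{a_r,x}$ is $\mathcal B_r$, and the rest of the spectrum consists of simple isolated eigenvalues. The operator is norm-continuous in $x$ on the set of non-periodic points.

\begin{lemma}\label{lem:gen}
For $v$ in a residual subset of $C^\omega_h$ and for every $r$, the set $\Sigma_{a_r}\setminus\mathcal B_r$ is non-empty, and each of its points lies in a non-degenerate interval contained in $\Sigma_{a_r}$.
\end{lemma}

\begin{proof}
We may fix $r$. Write $f=f_{a_r}$, and let $x_0$ be a periodic point. Let $E_+=\max\mathcal B_r$, and let $\varphi$ be the normalized positive $q$-periodic solution of $H_{x_0}\varphi=E_+\varphi$. Put
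\[
\Gamma(v)=\sum_{j=0}^{q-1}\varphi(j)^2\,(v\circ f^j)'(x_0).
\]
The condition $\Gamma(v)\ne0$ is open. It is dense, because $v'(x_0)$ can be changed without changing the values of $v$ on the orbit or its derivatives at the other points of the orbit.

Suppose that $\Gamma(v)<0$, and take $x$ slightly to the left of $x_0$. Then $f^{iq}x=x_0-\xi_i$ in $\T$, where $\xi_i\to0$. Since the multiplier is $1$, we have $\xi_i\ge c/i$. Let $\chi\ne0$ be a smooth real function supported in $(1,2)$, and set
\[
\psi(iq+j)=\varphi(j)\chi(i/m),\qquad0\le j<q .
\]
Summation by parts gives $\langle\psi,(H_{x_0}-E_+)\psi\rangle\ge-C/m$. Moreover,
\[
\langle\psi,(H_x-H_{x_0})\psi\rangle
=\sum_i\chi(i/m)^2\big(|\Gamma(v)|\xi_i+O(\xi_i^2)\big)\ge c'>0
\]
for large $m$. So $H_x$ has spectrum above $E_+$. If $\Gamma(v)>0$, take $x$ to the right of $x_0$ and use negative times. This proves the first assertion.

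For the second, fix a countable dense set $X$ of non-periodic points lying on distinct orbits. Let $x\ne y$ be in $X$, and suppose that $H_x$ and $H_y$ have a common eigenvalue outside $\mathcal B_r$. Near $v$ it continues to two analytic functions $E_x(v)$ and $E_y(v)$. The differential of $E_x$ is integration against the probability measure $\sum_n|\psi_x(n)|^2\delta_{f^nx}$, where $\psi_x$ is the normalized eigenvector, and similarly for $y$. These measures are carried by disjoint orbits, so some trigonometric polynomial distinguishes them. Thus $\{E_x=E_y\}$ is locally a hypersurface.

As $C^\omega_h\times\R$ is separable, countably many such hypersurfaces contain all $v$ for which a coincidence occurs. For any other $v$, an eigenvalue outside $\mathcal B_r$ is a continuous function of $x$ which is constant on no interval. Its range is the required interval.
\end{proof}

\subsection{The inductive step}

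Fix $v$ as in Lemma~\ref{lem:gen}, and $\ell>0$. Call a non-degenerate compact interval $J$ \emph{good for $r$} if $J\subset\Sigma_{a_r}$ and $L_{a_r}>\ell$ on $J$.

\begin{lemma}\label{lem:step}
If $J$ is good for $r$, then there are rationals $r'>r$, arbitrarily close to $r$, such that $J$ contains an interval which is good for $r'$.
\end{lemma}

\begin{proof}
Take $r'=p'/q'$ with $p'q-pq'=1$ and $q'\to\infty$, and write $a=a_r$, $a'=a_{r'}$. Then $a'$ decreases to $a$. We first show that the number of bands of $\mathcal B_{r'}$ which meet $J$ stays bounded.

Choose $\sigma>0$ with $J^{2\sigma}\cap\mathcal B_r=\varnothing$. Let $W$ be a union of $q$ small open arcs around the periodic points of $f_a$. If the arcs are small enough and $a'$ is close to $a$, then every orbit segment of $f_{a'}$ contained in $W$ follows the periodic orbit of $f_a$ so closely that \eqref{eq:comp} applies with this $\sigma$. Since $N_a(J^{2\sigma})=0$, \eqref{eq:add} and \eqref{eq:per} show that the product along such a segment satisfies $w(\cdot,J^\sigma)\le C$, whatever its length.

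Outside $W$ we have $f_{a'}^q(y)-y-p\ge f_a^q(y)-y-p\ge c>0$. As $qr'-p=1/q'$, the map $f_{a'}^q-p$ sends each periodic point of $f_{a'}$ to its right neighbour. So at most $1/c$ of these points lie outside $W$. One period thus splits into a bounded number of single steps and of segments contained in $W$. By \eqref{eq:add} and \eqref{eq:per}, $q'N_{a'}(J^\sigma)\le C$. The bands have measure $1/q'$ and length $O(1/q')$, which proves the claim.

Along a subsequence, the bands meeting $J$ converge to a finite set. Choose a non-degenerate compact interval $J_1$ in the interior of $J$ which avoids this set. It stays at a positive distance from $\mathcal B_{r'}$. By (c) and \eqref{eq:Th}, $L_{a'}\to L_a$ uniformly on $J_1$, so $L_{a'}>\ell$ on $J_1$ for large $q'$. By (b), $\Sigma_{a'}$ meets the interior of $J_1$. Lemma~\ref{lem:gen} now gives a non-degenerate interval in $J_1\cap\Sigma_{a'}$.
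\end{proof}

\subsection{Passing to the limit}

Start with any non-integer rational $r_1$. By Lemma~\ref{lem:gen}, some interval $J_1$ is good for $r_1$, with some $\ell>0$. Lemma~\ref{lem:step} produces rationals $r_1<r_2<\cdots$ and intervals $J_1\supset J_2\supset\cdots$, with $J_i$ good for $r_i$. We choose the increments so small that $\alpha=\lim r_i$ is as close to $r_1$ as we wish, and lies in $(r_i,r_i+\eta_{r_i})$ for every $i$. Since $\eta_{p/q}\le q^{-4}$, the number $\alpha$ is irrational. Hence $\alpha\in\mathcal G_b$ and $a_{r_i}\to a(\alpha)$.

Let $E\in\bigcap_iJ_i$. By (a) and (c),
\[
E\in\Sigma_{a(\alpha)},\qquad L_{a(\alpha)}(E)\ge\ell .
\]
By part (1) of the theorem, $E$ is a limit of energies with zero exponent. So $L_{a(\alpha)}$ is discontinuous at $E$.\qed

\end{document}
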